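\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\bO}{\boldsymbol\Omega}
\newcommand{\bD}{\boldsymbol\Delta}
\newcommand{\bTh}{\boldsymbol\Theta}
\newcommand{\bK}{\mathbf K}
\newcommand{\bT}{\mathbf T}
\newcommand{\bG}{\mathbf G}

\title{Quadratic perturbations of reversible quadratic systems with one center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the period annulus of every reversible quadratic system with a
single center has cyclicity at most three under quadratic perturbations. The
bound is sharp, and the cyclicity is exactly two outside two explicit triangles
and three points of the parameter plane. The orbits are in general
transcendental, so we do not use Picard--Fuchs equations. Instead, we write the
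generating functions as integrals of order one half of functions of two points,
and show that the necessary Wronskian inequalities survive this integration.
\end{abstract}

\section{Introduction}

The quadratic vector fields with a center fill four irreducible algebraic sets:
the Hamiltonian set $Q_3^H$, the reversible set $Q_3^R$, the generalized
Lotka--Volterra set $Q_3^{LV}$ and the codimension-four set $Q_4$, see
\cite{Z}. The infinitesimal Hilbert problem in degree two asks for the
cyclicity of their open period annuli. This is the largest number of limit
cycles which a small quadratic perturbation can produce near a compact part of
the annulus. It is conjectured that the cyclicity never exceeds three
\cite{Z,I98}.

The conjecture is proved in $Q_3^H$, see \cite{HI,G,I96,CLY}, and for
Lotka--Volterra systems with two real invariant lines \cite{Z}. For generic
centers in $Q_4$, Gavrilov and Iliev \cite{GI} obtained the bound eight, Zhao
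\cite{Zh} the bound five, and Meng and Zhao \cite{MZ} have recently reached
three. The reversible systems form a two-parameter family whose first integral
contains an arbitrary real exponent. To our knowledge, the published sharp
bounds for their period annuli concern isolated systems and one-parameter
subfamilies, mostly with elliptic orbits. We refer to \cite{CJ,ILY,GGI} and to
the survey in \cite{MZ}.

A reversible quadratic system can be written as
\begin{equation}\label{sys}
\dot x=y(1+bx),\qquad \dot y=-x(1+ax)+Fy^2,\qquad b\ge0,
\end{equation}
where $(a,b,F)\neq0$ matters only up to a factor. The origin is its only center
if and only if $a(b-a)\le0$. Put $a_*=(3F-b)/5$ and consider, in the projective
plane of parameters, the open triangles
$$
\mathcal T_1=\{a_*<a<\min(0,F)\},\qquad
\mathcal T_2=\{F<a<a_*\}\cup\{b<a_*<a<F\}.
$$
We call the points $(a:b:F)=(0:3:1)$, $(1:1:2)$, $(-1:2:-1)$ \emph{exceptional}.
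The first two form $Q_3^R\cap Q_4$ and the third is the Hamiltonian triangle.
Iliev proved that the cyclicity is three at each of them \cite{I96,I97,I98}.

\begin{theorem}\label{main}
The open period annulus of any reversible quadratic system with a single center
has cyclicity at most three under quadratic perturbations. The cyclicity is two
at every non-exceptional point outside $\mathcal T_1\cup\mathcal T_2$. It is
three on a non-empty open subset of each of the two triangles.
\end{theorem}

The theorem includes the Hamiltonian and Lotka--Volterra systems in
(\ref{sys}), where second-order perturbations are needed. It does not cover the
systems with two centers, $0<a<b$, nor the cycles born from the boundary of the
annulus.

Here is an outline of the proof. We cut the ovals by the lines
$y/(1+ax)=\mathrm{const}$. All generating functions are then obtained from one
kernel $T(t,h)$, where $t$ labels the line and $h$ the oval. This kernel is a
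half-order integral, in $t$, of a function $\Delta$ whose derivatives depend
rationally on the two intersection points. The Wronskians of
$\Delta,\Delta_h,\Delta_{hh}$ are estimated by a table of signs
(Proposition~\ref{signs}). Reducing a Chebyshev property to functions of two
points is the idea of Grau, Ma\~nosas and Villadelprat \cite{GMV}, but their
criterion requires an integration of high order. Proposition~\ref{frac} allows
the order one half. It rests on the classical three-term Pl\"ucker identity,
used as in the Christoffel and Geronimus transformations of moment
determinants. Outside the triangles we obtain a Chebyshev space of dimension
three. In $\mathcal T_2$ the generating functions lie in a Chebyshev space of
dimension four. In $\mathcal T_1$ we first apply a first-order operator, as is
done in \cite{GI}.

\section{Remarks about the reversible case}\label{s2}

Throughout the paper,
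$$
\beta=b-a,\qquad c=a\beta\le0,\qquad m=2(F-a).
$$
In the half-plane $1+bx>0$ we use the coordinate $s=\int_0^x dx/(1+bx)$. System
(\ref{sys}) has the first integral
$$
H=\tfrac12e^{-2Fs}y^2+V(s),\qquad V(s)=\int_0^se^{-2Fs}x(1+ax)\,ds .
$$
Let $J$ be the interval of values of $s$ where $1+ax>0$, and let $h_*$ be the
smaller of the limits of $V$ at the ends of $J$. The period annulus consists of
the ovals $H=h$, $0<h<h_*$. If $c<0$, one end of $J$ is a saddle and $h_*$ is
finite. Put
$$
v=\frac{x}{1+ax},\qquad \rho=\frac{e^{2Fs}}{(1+ax)^2},\qquad
z=\frac{y^2}{2(1+ax)^2}.
$$
In this section and the next one, a prime denotes $d/ds$. We have
\begin{equation}\label{basic}
v'=g(v):=(1+\beta v)(1-av),\qquad \rho'=(m-2cv)\rho,\qquad V'=v/\rho ,
\end{equation}
and both factors of $g$ are positive on $J$. The oval is the graph
$$
z=\zeta(s):=\rho\,(h-V),\qquad \zeta'=m\zeta-(1+2c\zeta)v .
$$
This graph does not meet the line $1+2cz=0$. Indeed, the sign of $\zeta'$ at
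the first and the last point of contact would force $m=0$, and then the line is
itself a solution. Hence $\zeta''=-(1+2c\zeta)g<0$ at every critical point, so
$\zeta$ has one non-degenerate maximum $z_m(h)$.

Besides the height $z\in[0,z_m]$ we use the coordinates $t\in[0,t_m]$ and
$\xi\in[0,\xi_m]$ given by
$$
t=\frac{z}{1+2cz},\qquad k=1-2ct=\frac1{1+2cz},\qquad
\xi=\int_0^t\frac{dt}{k},
$$
and the abbreviations
$$
v_0=mt,\qquad u=v-v_0,\qquad g_0=g(v_0),\qquad \mu=mk,\qquad r=a+cmt .
$$
For $z<z_m$, the equation $\zeta(s)=z$ has two roots $s_-<s_+$. They solve
\begin{equation}\label{Vz}
V_z(s):=V+z/\rho=h,\qquad\text{where}\quad V_z'=\frac{u}{k\rho}.
\end{equation}
Thus $u<0$ at $s_-$ and $u>0$ at $s_+$. In particular, $v_0$ is a value of $v$,
so both factors of $g_0$ are positive. Define
$$
\Omega=\int_{s_-}^{s_+}\frac{ds}{\rho},\qquad
\Delta=\int_z^{z_m}\Omega\,dz,\qquad K=\int_t^{t_m}\Delta\,dt,\qquad
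\tO=k^{-3/2}\Omega,
$$
$$
T(t,h)=\int_t^{t_m}(\tau-t)^{1/2}\,\tO(\tau,h)\,d\tau,\qquad
I_j(h)=\int_0^{t_m}t^{j-1/2}\,\tO\,dt .
$$
The functions $\Omega,\Delta,K,T$ are positive analytic functions multiplied by
$t_m-t$ raised to the powers $\frac12,\frac32,\frac52,2$, respectively. Also
$dt_m/dh>0$, and $t_m\sim h$ as $h\to0$. Note that $I_1=T(0,h)$ and
$I_0=-2T_t(0,h)$.

Finally, define $\Upsilon(t)$, $\varkappa(t)$ and $Y(h)$ by $\Upsilon(0)=1$ and
\begin{equation}\label{ups}
\Upsilon_t=\beta\varkappa,\qquad
\varkappa=\frac{5(r-a_*)}{k(1+\beta v_0)}\,\Upsilon,\qquad
Y=\int_0^{t_m}\varkappa\,T\,dt .
\end{equation}
The weight $\varkappa$ vanishes identically only if $a=a_*$ and $cm=0$, that
is, at the exceptional points. Elsewhere $I_0$, $I_1$, $Y$ vanish at $h=0$ to
the orders $1$, $2$ and $3$ or $4$. They span a three-dimensional space
$\mathcal M$, which will turn out to be the space of generating functions.

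\section{Differential identities}\label{s3}

Below, $\sum$ is the sum over the two points $s_\pm$, and integrals in $s$ run
from $s_-$ to $s_+$. We write $D=\partial/\partial\xi$ at fixed $h$, and take
derivatives in $h$ at fixed $z$. By (\ref{basic}) and (\ref{Vz}),
\begin{equation}\label{mean}
\int\frac{u\,ds}{\rho}=0,\qquad
\mu\Omega=\frac1{\rho(s_-)}-\frac1{\rho(s_+)} .
\end{equation}
At each of the two points we have $Ds_\pm=-1/u$ and
$\partial_hs_\pm=k\rho/u$, and therefore
$$
Dk=-2ck,\quad Du=-\frac gu-\mu,\quad D\log\rho=2c-\frac\mu u,\quad
D\log g=c-\frac{g-g_0}{u^2}.
$$
Put $\Gamma=k^2\rho g/|u|^3$ and $\chi=g_0+\mu u$. Then $\Delta_h=s_+-s_-$ and
\begin{equation}\label{der}
-D\Omega=\sum\frac1{\rho|u|},\quad \Omega_h=\sum\frac k{|u|},\quad
\Omega_{hh}=-\sum\Gamma,\quad \Delta_{hh}=\sum\frac{k\rho}{|u|},
\end{equation}
\begin{equation}\label{logs}
D\log\frac k{|u|}=\frac g{u^2}+\frac\mu u-2c,\qquad
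D\log\Gamma=\frac{2g}{u^2}+\frac{\chi}{u^2}+\frac\mu u-c,
\end{equation}
\begin{equation}\label{chi}
D\chi=cg_0-\Bigl(c+\frac\mu u\Bigr)\chi .
\end{equation}
Along the oval $\xi'=mt-v$, so $mt-v$ has zero integral between $s_-$ and
$s_+$. Since $K_h=\int(s_+-s_-)\,dt$, this gives $mK_h=\int u\,ds$, whence
\begin{equation}\label{Khh}
mK_{hh}=k\,\bigl(\rho(s_+)-\rho(s_-)\bigr).
\end{equation}

Next we compute the first Poincar\'e--Pontryagin--Melnikov function. By Green's
formula, for a quadratic perturbation it equals
$$
M[Q]=\iint_{H<h}\frac{e^{-2Fs}\,Q}{1+bx}\,ds\,dy,\qquad
Q\in\operatorname{span}(1,x,x^2,y^2).
$$
Let $\varpi=1/(\rho(1+\beta v))$ and $\Phi=\int\varpi\,(\zeta-z)^{3/2}ds$. Then
\begin{equation}\label{exact}
\bigl(\varpi(\zeta-z)^{3/2}\bigr)'=
\varpi(\zeta-z)^{1/2}\Bigl((F-b)(\zeta-z)-\frac{3u}{2k}\Bigr).
\end{equation}
We integrate, multiply by $\beta$, and use
$\beta u=(1+\beta v)-(1+\beta v_0)$ together with
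$\int(\zeta-z)^{1/2}ds/\rho=-k^{1/2}T_t$. The result is
$$
k(1+\beta v_0)\Phi_t-\beta(F-b)\Phi=\tfrac32k^{-1/2}T_t ,
$$
that is, $\bigl(k^{3/2}(1+\beta v_0)\Upsilon\Phi\bigr)_t=\frac32\Upsilon T_t$.
Hence the value $\Phi_0$ of $\Phi$ at $z=0$ equals $\frac32(I_1+\beta Y)$.
Using (\ref{mean}) and (\ref{exact}), we find
$$
M[(1+ax)(1+bx)]=\sqrt2\,I_0,\qquad M[x(1+bx)]=\sqrt2\,mI_1,
$$
$$
M[y^2]=\tfrac{4\sqrt2}3\,\Phi_0,\qquad M[x(1+ax)]=(F-b)M[y^2].
$$
Therefore
\begin{equation}\label{inM}
M[Q]\in\mathcal M=\operatorname{span}(I_0,I_1,\Phi_0)\qquad
\text{if }\beta\ne0 .
\end{equation}

The remaining identities will be needed only in $\mathcal T_1$, where
$cm\neq0$. Put
$$
\varphi=F(F-b),\quad \Lambda=2\varphi(b-2F),\quad \sigma_0=a+F-b,\quad
N=(\sigma_0+\Lambda h)\frac{\partial}{\partial h}.
$$
We have
$$
\rho(\sigma_0+\Lambda V)=R(v):=\sigma_0(1+mv)+\tfrac12cmv^2,
$$
because both sides solve $R'=(m-2cv)R+\Lambda v$ and agree at $s=0$. So
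$N\zeta=\Lambda\zeta+R(v)$, and $N\Phi_0$ is a combination of $\Phi_0$ and
$M[(1+ax)^2R(v)]$. By (\ref{inM}), there is a real $\lambda$ such that
\begin{equation}\label{Nl}
(N-\lambda)\Phi_0\in\operatorname{span}(I_0,I_1).
\end{equation}
With $\sigma=r+F-b$, expansion around $v_0$ gives, at $s_\pm$,
\begin{equation}\label{sig}
\rho(\sigma_0+\Lambda h)=R(v)+\Lambda z
=\frac{\sigma g_0}{k}+m\sigma u+\frac{cm}2u^2 .
\end{equation}
Moreover, (\ref{basic}) and (\ref{mean}) yield
$$
\sum\frac{|u|}{\rho}=g_0\Omega+c\int\frac{u^2ds}\rho,\qquad
\int\frac{u^2ds}\rho=k^{1/2}\int_t^{t_m}g_0\tO\,dt ,
$$
where the second equality is checked by differentiation in $t$. Substituting in
the formula for $\Omega_h$, we obtain
$$
N\tO=-\sigma g_0k\,\tO_t+\bigl(3c\sigma g_0-\sigma\mu^2+\tfrac12c\mu g_0\bigr)\tO
+\frac{c^2m}2\int_t^{t_m}g_0\tO\,dt .
$$
Let $\delta=r-a=cmt$ and $\eta=r(r-b)=-c+(2a-b)\delta+\delta^2$. Then
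$cg_0=-\eta$, $\mu=2(F-r)$ and $\sigma\mu=2(\varphi-\eta)$. Integration by
parts gives
\begin{equation}\label{NI}
NI_j=\Lambda I_j+\int_0^{t_m}t^{j-1/2}\,\frac\eta\delta
\Bigl(2j\eta-(2j-1)\varphi+c+\frac{2j}{2j+1}\delta^2\Bigr)\tO\,dt .
\end{equation}
For $j=0$ the integral is a finite part at $t=0$, and the finite part of
$\int t^{-3/2}\tO\,dt$ is $-4T_{tt}(0,h)$. Thus
\begin{equation}\label{NI0}
NI_0\in\operatorname{span}\bigl(T_{tt}(0,h),I_0,I_1\bigr).
\end{equation}
For $j=1$, the terms of degree at least two in
$\eta(2\eta-\varphi+c+\frac23\delta^2)$ are
$$
\bigl(2(2a-b)^2-\tfrac{11}3c-\varphi\bigr)\delta^2
+\tfrac{14}3(2a-b)\delta^3+\tfrac83\delta^4 .
$$
In $\mathcal T_1$ we have $c<0$, $cm<0$, $2a-b<-b$ and $\varphi<\frac34b^2$.
So these terms are positive multiples of $t^2,t^3,t^4$. For $j\ge2$, the
integral $I_j$ is a positive multiple of $\int_0^{t_m}t^{j-2}T\,dt$. Hence, in
$\mathcal T_1$, there is a quadratic polynomial $p$ with positive coefficients
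such that
\begin{equation}\label{NI1}
NI_1\in\operatorname{span}\Bigl(I_0,\ I_1,\ \int_0^{t_m}p(t)\,T\,dt\Bigr).
\end{equation}

\section{Proof of Theorem \ref{main}}\label{s4}

We deduce the theorem from five propositions. The first is a form of the
reduction to essential perturbations in \cite{Z,I98}, and the second is a
variant of P\'olya's mean value theorem \cite{P}.

\begin{proposition}\label{red}
At a non-exceptional point, the cyclicity is at most the largest number of
zeros in $(0,h_*)$, counted with multiplicity, of a non-zero function in
$\mathcal M$. It is at least the largest number of sign changes of such a
function.
\end{proposition}

For row vectors $A_1,\dots,A_j$, let $[A_1,\dots,A_j]$ be the determinant formed
by their components with numbers $j-1,\dots,1,0$, in this order. For a vector
function $\phi=(\phi_0,\phi_1,\dots)$ of one variable, put
$$
W_j(\phi)=[\phi,\phi',\dots,\phi^{(j-1)}],
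$$
where a prime now denotes the derivative in that variable. If $W_1,\dots,W_n$
do not vanish on an interval, then $\phi_0,\dots,\phi_{n-1}$ span a
\emph{Chebyshev space}: each non-zero element has at most $n-1$ zeros, counted
with multiplicity \cite{P,K}.

\begin{proposition}\label{polya}
Let $\phi$ be analytic on $(0,l]$, with $W_j(\phi)>0$ for $j<n$,
$W_n(\phi)\ge0$ and $W_n(\phi)\not\equiv0$. Then, for $j\le n$ and
$0<d\le l$, the function
$$
d_1\mapsto[\phi(d_1),\phi(d),\phi'(d),\dots,\phi^{(j-2)}(d)]
$$
is positive on $(0,d)$, apart from isolated zeros. Consequently, if $w>0$ is
smooth and $w\phi_0,\dots,w\phi_{n-1}$ are integrable at $0$, then
$W_j\bigl(\int_0^dw\phi\bigr)>0$ for all $j\le n$.
\end{proposition}

\begin{definition}
Let $\phi=(\phi_0,\dots,\phi_{n-1})$, where $\phi_j$ is $d^{\,\nu+n-1-j}$ times
an analytic function on $[0,l]$ which does not vanish at $0$, and $\nu>-1$. We
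call $\phi$ \emph{$(p_1,\dots,p_{n-1})$-regular} if $W_n(\phi)\ge0$ on $(0,l]$
and, when $n>1$, the first $n-1$ components of $\phi'-p_1\phi$ form a
$(p_2,\dots,p_{n-1})$-regular function.
\end{definition}

We write $\kappa*\phi=\int_0^d\kappa(d-d_1)\phi(d_1)\,dd_1$ and
$E_q\phi=e^{qd}*\phi$. For $\omega\ge0$ let
$$
\kappa_\omega(d)=\Bigl(\frac{1-e^{-\omega d}}{\omega}\Bigr)^{-1/2},\qquad
\kappa_0(d)=d^{-1/2}.
$$

\begin{proposition}\label{frac}
Let $\phi$ be $(p_1,\dots,p_{n-1})$-regular, with all $p_i\ge0$. Then
$W_j(\phi)>0$ for $j<n$. Moreover, $\kappa_\omega*\phi$ is regular with the same
$p_i$, and so is $\phi+\varepsilon E_q\phi$ whenever
$\varepsilon\ge\max(0,q)$.
\end{proposition}

Now fix $h$, and put $\omega=-2c\ge0$ and $\vartheta=h_*-h$. To a function
$P(t,h)$ we attach the vector
$$
\mathbf P=\bigl(P,\ P_h,\ P_{hh},\ (\vartheta P_{hh})_h\bigr),
$$
regarded as a function of $d=\xi_m-\xi\in(0,\xi_m]$. The last component will be
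used only when $c<0$, so that $\vartheta$ is finite.

\begin{proposition}\label{signs}
The first three components of $\bD$ form a $(0,0)$-regular function. If
$cm\ne0$, then $\bK/k$ is $(\omega,0,0)$-regular.
\end{proposition}

\begin{proposition}\label{kernel}
We have $W_1(\bT)>0$, $W_2(\bT)>0$ and $W_3(\bT)\ge0$. Let $cm\ne0$, let $p$ be
a polynomial with non-negative coefficients and $p(0)>0$, and let
$G=\int_t^{t_m}pT\,dt$. Then $W_j(\bG)>0$ for $j\le3$, and $W_4(\bG)\ge0$.
\end{proposition}

None of these Wronskians vanishes identically, since the components have
distinct orders at $d=0$.

\medskip\noindent
\textbf{Proof of Theorem \ref{main}, assuming Propositions
\ref{red}--\ref{kernel}.}
The exceptional points are covered by \cite{I96,I97,I98}, so we exclude them.
Observe that the Wronskian in $h$ of at most four functions $P_i(0,h)$ equals,
up to a non-vanishing factor, the bracket of the vectors $\mathbf P_i$ at $t=0$.

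\emph{Outside the triangles.} The weight $\varkappa$ has the sign of $r-a_*$.
Suppose that it changes sign on $(0,t_m)$. Then $cm\neq0$. Since
$r-F=(a-F)k$, the point $r$ moves away from $F$ as $t$ grows. Since
$r(b-r)=cg_0<0$, it stays off $[0,b]$. So $a$ lies strictly between $F$ and
$a_*$, and $a$, $a_*$ are on the same side of $[0,b]$. These conditions
describe $\mathcal T_1\cup\mathcal T_2$.

Outside the triangles, $\varkappa$ therefore keeps its sign. The Wronskians of
$I_1$ and of $(I_1,I_0)$ do not vanish, by Proposition~\ref{kernel}. That of
$(I_1,I_0,Y)$ is a non-zero multiple of
$$
\int_0^{t_m}\varkappa(t)\,
\bigl[\bT,\ \bT|_{t=0},\ \bT'|_{t=0}\bigr]\,dt ,
$$
which is not zero by Proposition~\ref{polya}. Thus $\mathcal M$ is a Chebyshev
space of dimension three, and the cyclicity is two by Proposition~\ref{red}.

\emph{The triangle $\mathcal T_2$.} Here $F<-b/2$ or $F>2b$. By (\ref{ups}),
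$$
(\log\Upsilon)_{tt}=\frac{2c^2(2F+b)}{Fk^2}
+\frac{\beta^2m^2(3F-b)}{2F(1+\beta v_0)^2}>0 ,
$$
so $\Upsilon_{tt}>0$. Take $p=1$ in Proposition~\ref{kernel}. Integration by
parts gives
$$
\beta Y=\Upsilon_t(0)\,G(0,h)+\int_0^{t_m}\Upsilon_{tt}\,G\,dt .
$$
The first three Wronskians of the system $(G(0,h),I_1,I_0,Y)$ are non-zero
multiples of $W_1(\bG)$, $W_2(\bG)$, $W_3(\bG)$ at $t=0$. The fourth is a
non-zero multiple of
$$
\int_0^{t_m}\Upsilon_{tt}\,
\bigl[\bG,\ \bG|_{t=0},\ \bG'|_{t=0},\ \bG''|_{t=0}\bigr]\,dt>0 .
$$
Hence $\mathcal M$ lies in a Chebyshev space of dimension four.

\emph{The triangle $\mathcal T_1$.} Take $p$ from (\ref{NI1}) and let
$$
\phi(h)=\bigl(G(0,h),\ I_1,\ I_0,\ T_{tt}(0,h)\bigr).
$$
By Proposition~\ref{kernel}, the first three Wronskians of $\phi$ do not vanish
and the fourth does not change sign. The fourth is not identically zero,
because the components have orders $3,2,1,0$ at $h=0$. So, after changing the
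signs of some components, $\phi$ satisfies the assumptions of
Proposition~\ref{polya}.

By (\ref{Nl}), (\ref{NI0}) and (\ref{NI1}), if $M\in\mathcal M$ then
$(N-\lambda)M$ is a combination of the components of $\phi$. Evaluating
(\ref{sig}) at $t=t_m$, where $u=0$ and $\sigma<0$, we see that
$\sigma_0+\Lambda h<0$ on $[0,h_*)$. Let
$w=\exp\bigl(-\lambda\int_0^hdh/(\sigma_0+\Lambda h)\bigr)$. As $M(0)=0$,
$$
wM=\int_0^h\frac{w}{\sigma_0+\Lambda h}\,(N-\lambda)M\,dh .
$$
By Proposition~\ref{polya}, $wM$ belongs to a Chebyshev space of dimension
four. In both triangles the cyclicity is therefore at most three.

\emph{Sharpness.} Each triangle has a side on the line $a=a_*$. At a point of
this side with $cm\ne0$, the function $Y$ has the sign of $cm$. At nearby points
of the triangle, $Y$ keeps this sign at a fixed level $h_1$. For small $h$,
however, it has the sign of $a-a_*$, which is the opposite one. Since
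$Y=O(h^3)$, adding suitable small multiples of $I_1$ and then of $I_0$ creates
two more sign changes. By Proposition~\ref{red}, the cyclicity at these points
is three. $\Box$

\medskip
It remains to prove the propositions.

\medskip\noindent
\textbf{Proof of Proposition \ref{red}.}
After an affine change and a rescaling of time, a quadratic system close to
(\ref{sys}) reads
$$
\dot Z=(i+\varepsilon_1)Z+i\bigl(AZ^2+B|Z|^2+C\bar Z^2\bigr).
$$
System (\ref{sys}) itself corresponds to $Z=-x+iy$, $\varepsilon_1=0$ and
$$
A=-\frac{a+b+F}4,\qquad B=\frac{F-a}2,\qquad C=\frac{b-a-F}4 .
$$
One of $A,B$ is non-zero, since the Hamiltonian triangle is excluded. We keep
it real by a rotation, denote by $\varepsilon_2$ the imaginary part of the
other, and put $\varepsilon_3=\operatorname{Im}C$. The real parts determine a
nearby system (\ref{sys}), whose first integral we use as the coordinate $h$.

We need the following facts from \cite{Z}, rewritten for our normalization. The
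origin is a center if $\varepsilon_1=\varepsilon_2=0$ and
$\varepsilon_3B(2A-B)=0$. The coefficients of $h,h^2,h^3,h^4$ in the
displacement function are, each modulo the preceding ones and up to a non-zero
factor, $\varepsilon_1$, $\operatorname{Im}(AB)$,
$$
\operatorname{Im}\bigl((2A-\bar B)(A+2\bar B)\bar BC\bigr),\qquad
(|B|^2-|C|^2)\operatorname{Im}\bigl((2A-\bar B)\bar B^2C\bigr).
$$
By the first fact, on any compact range of $h$ the displacement equals
$$
\varepsilon_1\mathcal D_1+\varepsilon_2\mathcal D_2
+\varepsilon_3\tau\mathcal D_3,\qquad \tau=\operatorname{Re}B\cdot
\operatorname{Re}(2A-B),
$$
where the $\mathcal D_i$ are analytic in the parameters. By the second, at the
unperturbed point $\mathcal D_1$ and $\mathcal D_2$ have orders $1$ and $2$ in
$h$. The order of $\mathcal D_3$ is $3$ or $4$, unless $A+2B=0$ and
$B(B^2-C^2)=0$, which are the exceptional points. So the three functions are
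independent.

At reversible points with $\beta\tau\ne0$, the $\mathcal D_i$ are multiples of
first Melnikov functions, and they lie in $\mathcal M$ by (\ref{inM}). Every
point under consideration is a limit of such points with $c<0$, and
$I_0,I_1,Y$ depend continuously on the parameters and stay independent. Hence
the $\mathcal D_i$ form a basis of $\mathcal M$ at every non-exceptional point.

Now divide a non-zero displacement by the norm of
$(\varepsilon_1,\varepsilon_2,\varepsilon_3\tau)$ and let the perturbation tend
to zero. A subsequence converges, with all derivatives, to a non-zero element
of $\mathcal M$. Conversely, a multiple of every non-zero element arises in
this way. Both assertions follow. $\Box$

\medskip\noindent
\textbf{Proof of Proposition \ref{polya}.}
The case $j=1$ is clear. For $j>1$, denote the function by $f(d_1)$. It equals
$W_{j-1}(d)\,\phi_{j-1}$ plus a combination of $\phi_0,\dots,\phi_{j-2}$, and it
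has a zero of order at least $j-1$ at $d$. Let $\mathcal P$ be the monic
operator of order $j-1$ which annihilates $\phi_0,\dots,\phi_{j-2}$. Then
$$
(-1)^{j-1}\mathcal Pf=W_{j-1}(d)\,W_j/W_{j-1}\ge0 ,
$$
with only isolated zeros. Since $W_1,\dots,W_{j-1}$ are positive, $\mathcal P$
is a product of $j-1$ differentiations and of multiplications by positive
functions \cite{P}. Integrating $j-1$ times backwards from $d$, we get $f>0$ on
$(0,d)$. Finally,
$W_j\bigl(\int_0^dw\phi\bigr)=w(d)^{j-1}\int_0^dwf\,dd_1$. $\Box$

\medskip
In the next three proofs we use the Pl\"ucker identity
\begin{equation}\label{pl}
[A,\mathcal R,C]\,[B,\mathcal R]-[B,\mathcal R,C]\,[A,\mathcal R]
=[A,B,\mathcal R]\,[\mathcal R,C],
\end{equation}
where $A,B,C$ are rows and $\mathcal R$ is a list of rows.

\medskip\noindent
\textbf{Proof of Proposition \ref{frac}.}
We argue by induction on $n$, the case $n=1$ being obvious. Let $\psi$ consist
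of the first $n-1$ components of $\phi'-p_1\phi$. The corresponding components
of $\phi$ vanish at $0$, so they equal $E_{p_1}\psi$. The induction hypothesis
and Proposition~\ref{polya} give $W_j(\phi)>0$ for $j<n$.

Let $\widetilde\phi=\phi+\varepsilon E_q\phi$. The first $n-1$ components of
$\widetilde\phi'-p_1\widetilde\phi$ are $\psi+\varepsilon E_q\psi$, which is
regular by induction. In particular, $W_{n-1}(\widetilde\phi)>0$. We have to
show that $W_n(\widetilde\phi)\ge0$. Put $f=E_q\phi$, so that
$$
\phi=f'-qf,\qquad \widetilde\phi=f'+(\varepsilon-q)f,\qquad
\theta:=\phi'+(\varepsilon-q)\phi=\widetilde\phi'-q\widetilde\phi .
$$
Apply (\ref{pl}) with $A=\widetilde\phi$, $B=\phi$,
$\mathcal R=(\theta,\dots,\theta^{(n-3)})$ and $C=\theta^{(n-2)}$. After row
operations it becomes
$$
W_n(\widetilde\phi)\,W_{n-1}(\phi)-W_n(\phi)\,W_{n-1}(\widetilde\phi)
=\varepsilon\,W_n(f)\,W_{n-1}(\theta).
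$$
Here $W_n(f)>0$ by Proposition~\ref{polya}. The first $n-1$ components of
$\theta$ are $\psi+(p_1+\varepsilon-q)E_{p_1}\psi$. As
$p_1+\varepsilon-q\ge p_1\ge0$, the induction hypothesis gives
$W_{n-1}(\theta)\ge0$. Hence $W_n(\widetilde\phi)\ge0$.

Now let $\omega>0$. Then
$\kappa_\omega=\sum_{j\ge0}\alpha_je^{-j\omega d}$ with all $\alpha_j>0$. For
$\alpha>0$, the rational function
$\alpha+\sum_{j\le l_0}\alpha_j/(X+j\omega)$ has exactly one zero to the left of
each pole and before the next one. It therefore equals
$$
\alpha\prod_{j\le l_0}\Bigl(1+\frac{\varepsilon_j}{X+j\omega}\Bigr),\qquad
\varepsilon_j>0 .
$$
By the Laplace transform, the operator
$\alpha+\sum_{j\le l_0}\alpha_jE_{-j\omega}$ is a positive multiple of a product
of operators $1+\varepsilon_jE_{-j\omega}$. So it preserves regularity.

Let $\alpha\to0$ and $l_0\to\infty$. The kernels converge in $L^1(0,l)$, and
with all derivatives on compact subsets of $(0,l]$. Split the convolution at
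$d/2$, and on each part differentiate the factor which is smooth there. This
shows that the convolutions converge with all derivatives at each $d>0$. The
defining inequalities thus pass to $\kappa_\omega*\phi$, whose components have
the required form with $\nu+\frac12$ in place of $\nu$. The case $\omega=0$
follows in the same way by letting $\omega\to0$. $\Box$

\medskip\noindent
\textbf{Proof of Proposition \ref{signs}.}
Since $\partial/\partial d=-D$, we have
$$
\bK'=k\bD,\qquad (\bK/k)'-\omega\bK/k=\bD,\qquad \bD'=\bO/k .
$$
Let $\gamma=-D\Omega/\Omega>0$ and $\bTh=\bO'-\gamma\bO$. Note that
$(\Omega/k)'>0$. We claim that the components have the following signs, where
the last column is asserted, as a set of weak inequalities, only for $cm\neq0$:
\begin{equation}\label{table}
\begin{array}{c|cccc}
 &0&1&2&3\\ \hline
\bK&+&+&+&+\\
\bD&+&+&+&-\\
\bO&+&+&-&+\\
\bTh&0&-&+&-
\end{array}
\end{equation}

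\emph{The first three columns.} The first three rows follow from (\ref{der})
and the definitions. For the last row we need two inequalities, valid at both
points $s_\pm$:
\begin{equation}\label{two}
\chi>0,\qquad \gamma+\mu/u>0 .
\end{equation}
Near $d=0$ the function $\chi$ is close to $g_0>0$. By (\ref{chi}) it solves a
linear equation in $d$ with the forcing term $-cg_0\ge0$, so it stays positive.
The second inequality is obvious where $\mu u\ge0$. Where $\mu u<0$,
(\ref{mean}) gives $|\mu|\Omega<1/\rho$, and then
$\gamma>1/(\rho|u|\Omega)>|\mu/u|$ by (\ref{der}). Now
$$
\Theta_1=-\sum\frac k{|u|}\Bigl(D\log\frac k{|u|}+\gamma\Bigr),\qquad
\Theta_2=\sum\Gamma\,(D\log\Gamma+\gamma).
$$
Both expressions in parentheses are positive, by (\ref{logs}), (\ref{two}) and
$c\le0$.

\emph{The last column.} Fix $z$ and let $h$ grow. The points $s_\pm$ move
outwards, so $|u|$ increases. We have
$$
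\frac g{u^2}=\Bigl(\frac{1+\beta v_0}u+\beta\Bigr)
\Bigl(\frac{1-av_0}u-a\Bigr),
$$
where both factors have the sign of $u$ and decrease in absolute value. So
$g/u^2$ decreases. By (\ref{logs}),
$$
u\,\frac{\partial}{\partial u}D\log\Gamma=
2u\,\frac{\partial}{\partial u}\frac g{u^2}-\frac{2\chi}{u^2}<0,
$$
so $D\log\Gamma$ decreases as well.

Next we show that $\vartheta k\rho/|u|=\vartheta/|V_z'|$ does not increase. The
derivative of $\log|V_z'|$ in $s$ is $g/u-m+2cv$, and the derivative of the
latter in $v$ is $c-g_0/u^2<0$. So $f=|V_z'|$ is log-concave on each side of
the minimum of $V_z$. Let $\dot f$ be its derivative in the outward direction.
We need $f^2+\vartheta\dot f\ge0$, which is clear if $\dot f\ge0$. Suppose
$\dot f<0$. Since $V_z\ge V$, the number $\vartheta$ does not exceed the
integral of $f$ from $s_\pm$ to the end of $J$. By log-concavity, this integral
is at most $f^2/|\dot f|$, as required.

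It follows that $\vartheta\Gamma=(\vartheta k\rho/|u|)\,kg/u^2$ decreases too.
This gives $\Delta_3\le0$ and $\Omega_3\ge0$. Also $\Theta_3\le0$, because
$\Theta_3$ is the $h$-derivative of
$\sum\vartheta\Gamma\,(D\log\Gamma+\gamma)$ with $\gamma$ held constant.

For $K_3$, consider $\zeta_*=\rho\,(h_*-V)$ on the interval where $V<h_*$.
Choose an end of $J$ at which $V\to h_*$. There $1/\rho\to0$. This is clear at
a saddle. At an infinite end, $1/\rho=V'/v$, and $|V'|$ is log-concave and
integrable. Hence, for every $z<\sup z_m$, the function $V_z$ increases to
$h_*$ towards this end. So all the sets $\{\zeta_*>z\}=\{V_z<h_*\}$ are
intervals adjacent to it. As $\zeta_*\le\sup z_m$, the function $\zeta_*$ is
monotone. Since $\vartheta\rho(s_\pm)=\zeta_*(s_\pm)-z$ and $K_{hh}>0$,
formula (\ref{Khh}) gives
$$
\vartheta K_{hh}=\frac k{|m|}\,\bigl|\zeta_*(s_+)-\zeta_*(s_-)\bigr| .
$$
This does not decrease with $h$, so $K_3\ge0$. Table (\ref{table}) is proved.

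\emph{The determinants.} As $\Theta_0=0$ and $\Theta_1<0$, the brackets
$[\bK,\bTh]$, $[\bD,\bTh]$, $[\bO,\bTh]$ are positive. In particular
$W_2(\bO)>0$, that is, $\Omega_1/\Omega_0$ decreases in $d$. Integrating twice,
we get $K_1/K_0>\Delta_1/\Delta_0>\Omega_1/\Omega_0$. So $[\bK,\bD]$,
$[\bK,\bO]$, $[\bD,\bO]$ are positive. For $A=\bD$ and for $A=\bK$,
$$
[A,\bO,\bTh]=A_2[\bO,\bTh]-\Omega_2[A,\bTh]+\Theta_2[A,\bO]>0 .
$$
With $A=\bD$ this means $W_3(\bD)>0$, which proves the first assertion.

Proposition~\ref{polya} now gives $W_3(\bK)>0$, that is, $[\bK,\bD,\bO]>0$. By
(\ref{pl}),
$$
[\bD,\bO]\,[\bK,\bD,\bTh]=[\bK,\bD]\,[\bD,\bO,\bTh]+[\bD,\bTh]\,[\bK,\bD,\bO],
$$
so $[\bK,\bD,\bTh]>0$. Finally, $W_4(\bK)$ is a positive multiple of
$$
K_3[\bD,\bO,\bTh]-\Delta_3[\bK,\bO,\bTh]+\Omega_3[\bK,\bD,\bTh]
-\Theta_3[\bK,\bD,\bO],
$$
and each term is non-negative by (\ref{table}). $\Box$

\medskip\noindent
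\textbf{Proof of Proposition \ref{kernel}.}
We have $k=e^{\omega\xi}$ and $dt=k\,d\xi$. In the variable $d$, the definition
of $T$ therefore reads
$$
\frac Tk=\frac{e^{\omega d}}{\kappa_\omega}*\frac\Omega k
=\tfrac12E_\omega\bigl(\kappa_\omega*\Delta'\bigr)
=\tfrac12(1+\omega E_\omega)(\kappa_\omega*\Delta).
$$
Let $G^0=\int_\xi^{\xi_m}T\,d\xi$. Since $G^0/k=E_\omega(T/k)$ and
$K/k=E_\omega\Delta$,
$$
\frac{G^0}k=\tfrac12(1+\omega E_\omega)\Bigl(\kappa_\omega*\frac Kk\Bigr).
$$
We may differentiate the first formula twice in $h$, and the second three
times, under the integral signs, because $\Delta$ and $K$ vanish at $d=0$ to
the orders $\frac32$ and $\frac52$. By Propositions \ref{frac} and \ref{signs},
the first three components of $\bT/k$ form a regular function, and $\bG^0/k$ is
regular if $cm\ne0$. This proves the assertion about $\bT$, and the assertion
about $\bG$ with $G^0$ in place of $G$.

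For $G$ itself, $W_j(\bG)>0$ for $j\le3$ by Proposition~\ref{polya}. The weight
$w=pk$ is positive and increases with $\xi$, and
$$
\bG=w\,\bG^0+\int_\xi^{\xi_m}w_\xi\,\bG^0\,d\xi .
$$
Hence $[\bG,\bG^0,\bT,\bT']\ge0$, by Proposition~\ref{polya} applied to
$\bG^0$. Identity (\ref{pl}) gives
$$
[\bG,\bT,\bT',\bT'']\,W_3(\bG^0)=
W_4(\bG^0)\,[\bG,\bT,\bT']+[\bG,\bG^0,\bT,\bT']\,W_3(\bT).
$$
The right-hand side is non-negative, and
$W_4(\bG)=w^3[\bG,\bT,\bT',\bT'']$. So $W_4(\bG)\ge0$. $\Box$

\medskip
The proof of Theorem \ref{main} is now complete.

\begin{thebibliography}{99}
\bibitem{CJ} C. Chicone, M. Jacobs, Bifurcation of limit cycles from quadratic
isochrones, \emph{J. Differential Equations} 91 (1991), 268--326.

\bibitem{CLY} S.-N. Chow, C. Li, Y. Yi, The cyclicity of period annuli of
degenerate quadratic Hamiltonian systems with elliptic segment loops,
\emph{Ergodic Theory Dynam. Systems} 22 (2002), 349--374.

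\bibitem{GGI} S. Gautier, L. Gavrilov, I. D. Iliev, Perturbations of quadratic
centers of genus one, arXiv:0705.1609.

\bibitem{G} L. Gavrilov, The infinitesimal 16th Hilbert problem in the quadratic
case, \emph{Invent. Math.} 143 (2001), 449--497.

\bibitem{GI} L. Gavrilov, I. D. Iliev, Quadratic perturbations of quadratic
codimension-four centers, arXiv:0811.4602.

\bibitem{GMV} M. Grau, F. Ma\~nosas, J. Villadelprat, A Chebyshev criterion for
Abelian integrals, \emph{Trans. Amer. Math. Soc.} 363 (2011), 109--129.

\bibitem{HI} E. Horozov, I. D. Iliev, On the number of limit cycles in
perturbations of quadratic Hamiltonian systems, \emph{Proc. London Math. Soc.}
69 (1994), 198--224.

\bibitem{I96} I. D. Iliev, The cyclicity of the period annulus of the quadratic
Hamiltonian triangle, \emph{J. Differential Equations} 128 (1996), 309--326.

\bibitem{I97} I. D. Iliev, Inhomogeneous Fuchs equations and the limit cycles in
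a class of near-integrable quadratic systems, \emph{Proc. Roy. Soc. Edinburgh
Sect. A} 127 (1997), 1207--1217.

\bibitem{I98} I. D. Iliev, Perturbations of quadratic centers, \emph{Bull. Sci.
Math.} 122 (1998), 107--161.

\bibitem{ILY} I. D. Iliev, C. Li, J. Yu, Bifurcations of limit cycles from
quadratic non-Hamiltonian systems with two centres and two unbounded
heteroclinic loops, \emph{Nonlinearity} 18 (2005), 305--330.

\bibitem{K} S. Karlin, \emph{Total Positivity}, Vol. I, Stanford University
Press, 1968.

\bibitem{MZ} Q. Meng, Y. Zhao, Cyclicity of period annuli of quadratic
codimension four centers, arXiv:2611.33230.

\bibitem{P} G. P\'olya, On the mean-value theorem corresponding to a given
linear homogeneous differential equation, \emph{Trans. Amer. Math. Soc.} 24
(1922), 312--324.

\bibitem{Zh} Y. Zhao, On the number of limit cycles in quadratic perturbations
of quadratic codimension four centers, arXiv:1011.2253.

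\bibitem{Z} H. \.Zo{\l}\c{a}dek, Quadratic systems with center and their
perturbations, \emph{J. Differential Equations} 109 (1994), 223--273.
\end{thebibliography}

\end{document}
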